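\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newtheorem{quest}[thm]{Question}

\DeclareMathOperator{\fl}{fl}
\newcommand{\jn}{\divideontimes}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}

\begin{document}
\title{Polytopes, flag $f$-vectors and Diophantine sets}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The $g$-theorem describes the flag $f$-vectors of simple polytopes. We prove
that in high dimensions no description of this kind exists for general convex
polytopes. The reason is a universality theorem: the set of solutions in natural
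numbers of any system of polynomial equations is the bijective linear image of a
linear section of the set $\mathcal F^d$ of flag $f$-vectors of $d$-polytopes,
for a suitable $d$. In one fixed dimension every recursively enumerable set is
the set of values of a linear function on a linear section of $\mathcal F^d$.
For every $d\geqslant 489$ no algorithm decides whether some $d$-polytope
satisfies a given system of linear inequalities in the flag numbers. For all
large $d$ the validity of a single linear inequality is undecidable on a class
of $d$-polytopes defined by four fixed linear equations. For simple polytopes
such problems are decidable in every dimension. Finally, for $d=11$ and
$d\geqslant 13$ the set $\mathcal F^d$ cannot be described by linear
inequalities, congruences and bounds of Macaulay type, even with auxiliary
unknowns. The proofs use the product and the coproduct of the Hopf algebra of
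polytopes, and the top coefficient of the toric $g$-polynomial.
\end{abstract}

\section{Introduction}

Two descriptions of face numbers serve as models in the theory of convex
polytopes. One is the theorem of Steinitz on $3$-polytopes. The other is the
$g$-theorem of Billera, Lee \cite{BL} and Stanley \cite{St1} on simple and
simplicial polytopes. Each is a finite list of linear conditions, supplemented
in the second case by the Macaulay inequalities
$g_{i+1}\leqslant g_i^{\langle i\rangle}$.

For general polytopes the natural object is the set $\mathcal F^d$ of flag
$f$-vectors of $d$-polytopes. Its linear span was found by Bayer and Billera
\cite{BB}. Buchstaber and Erokhovets \cite{BE} encoded flag $f$-vectors by ring
homomorphisms from the rings of polytopes to quasi-symmetric functions, and
described the images of integer combinations of polytopes. Their paper ends with
the problem of finding a criterion for a function to be the image of a single
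polytope, that is, of describing $\mathcal F^d$.

Several results suggest that this problem is hard. Sj\"oberg and Ziegler
\cite{SZ} showed that for $d\geqslant 6$ the $f$-vectors of $d$-polytopes are
not the lattice points of a semi-algebraic set. The same holds for simplicial
polytopes, however, so this property does not rule out an analogue of the
$g$-theorem. Nevo \cite{N1} proposed to measure the difficulty by computational
complexity, and suggested that the closed cone spanned by the $f$-vectors may be
undecidable. In \cite{N2} he reduced questions on divisors of integers to
questions on $f$-vectors of polytopes of growing dimension. For Gorenstein*
posets of rank five, conditions involving products of integers appear in the
characterization of flag $f$-vectors by Murai and Nevo \cite{MN}.

In this paper we show that the linear sections of $\mathcal F^d$ are as
complicated as arbitrary Diophantine equations. Every set
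$$
\{x\in\N^{\nu}\colon q_1(x)=\dots=q_m(x)=0\},\qquad q_j\in\Z[x_1,\dots,x_\nu],
$$
is the bijective linear image of a linear section of some $\mathcal F^d$
(Theorem~\ref{Univ}). Here $\N=\{0,1,2,\dots\}$. This is an arithmetic
counterpart of Mn\"ev's universality theorem for realization spaces \cite{Mn}.

It follows that linear questions on flag numbers are undecidable in a fixed
dimension (Theorems~\ref{Ineq} and~\ref{Five}). To our knowledge these are the
first undecidability results for linear problems on flag $f$-vectors of convex
polytopes. They separate general polytopes from simple ones, for which the same
questions are decidable (Corollary~\ref{Simple}). They also lead to a negative
answer to the problem of \cite{BE}, if a criterion is understood to have the
form of the $g$-theorem (Theorem~\ref{NoG}).

The difficulty is to force an exact multiplication by linear conditions. The
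coproduct of the Hopf algebra of polytopes shows that the sums
$$
\sum_{F}\varphi(F)\,\psi(P/F),
$$
taken over the faces $F$ of a given dimension, are linear in the flag $f$-vector
of $P$ whenever $\varphi$ and $\psi$ are linear. This is Kalai's convolution
\cite{Kal}. Such a sum is a product when only one face contributes. We isolate
one face by means of the coefficient $g_k$ of the toric $g$-polynomial in
dimension $2k$. This coefficient is a nonnegative integer, and it vanishes on
every nontrivial join. The passage from multiplication to undecidability uses
Hilbert's tenth problem, as in the theorem of Hatami and Norine \cite{HN} on
inequalities between graph densities.

Our results concern flag $f$-vectors in high dimensions. We do not settle the
corresponding questions for ordinary $f$-vectors, for $d=4$, or for a single
linear inequality on the class of all $d$-polytopes.

The paper is organized as follows.

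Section 2 collects the necessary facts on polytopes.
\begin{itemize}
\item[-] part 2.1 recalls face polytopes and joins;
\item[-] part 2.2 introduces flag functionals and their convolution;
\item[-] part 2.3 deals with the toric $g$-polynomial;
\item[-] part 2.4 recalls the $g$-theorem and defines marked polytopes.
\end{itemize}

Section 3 contains the main construction.
\begin{itemize}
\item[-] in part 3.1 we study chains of faces in a join;
\item[-] in part 3.2 we write linear equations that isolate one chain of faces
in an arbitrary polytope;
\item[-] in part 3.3 we determine the resulting section of $\mathcal F^d$.
\end{itemize}

The universality theorem is proved in Section 4, and the undecidability theorems
in Section 5. Section 6 returns to the problem of describing $\mathcal F^d$ and
lists open questions.

\section{Polytopes}

\subsection{Definitions and constructions}

Polytopes are convex and are considered up to combinatorial equivalence. The
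faces of $P$ include $\varnothing$ and $P$, and they form the lattice $L(P)$.
The \emph{rank} of $P$ is $\rho(P)=\dim P+1$, so that $\rho(\varnothing)=0$. For
faces $F\subseteq G$ the interval $[F,G]$ is the face lattice of a polytope
$G/F$ of rank $\rho(G)-\rho(F)$.

The \emph{join} $P\jn Q$ is the convex hull of copies of $P$ and $Q$ placed in
skew affine subspaces. We have $L(P\jn Q)=L(P)\times L(Q)$, see
\cite[Section 2.1]{BE}. Hence ranks add, the faces of $P\jn Q$ are the joins of
a face of $P$ and a face of $Q$, and
\begin{equation}\label{Interval}
(G\jn G')/(F\jn F')=(G/F)\jn(G'/F').
\end{equation}
A simplex is a join of points, so a join of simplices is a simplex.

\subsection{Flag functionals}

Let $P$ be a $d$-polytope and $S\subseteq\{0,\dots,d-1\}$. The \emph{flag
number} $f_S(P)$ counts the chains of faces whose set of dimensions is $S$. In
particular, $f_{\varnothing}=1$. Put $\fl(P)=(f_S(P))_S$ and
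$$
\mathcal F^d=\{\fl(P)\colon \dim P=d\}.
$$

\begin{defin}
A \emph{flag functional of rank $d+1$} is an integer linear combination of the
flag numbers of $d$-polytopes. A \emph{linear section} of $\mathcal F^d$ is the
set of its points at which finitely many given flag functionals vanish.
\end{defin}

We write $\one$ for the functional $f_\varnothing$ of any rank. Thus linear
equations and inequalities may have constant terms.

\begin{defin}[\cite{Kal}]
Let $\varphi$ and $\psi$ be flag functionals of positive ranks $\rho$ and
$\sigma$. Their \emph{convolution} is the function on polytopes of rank
$\rho+\sigma$ given by
$$
(\varphi\star\psi)(P)=\sum_{F\subset P,\ \rho(F)=\rho}\varphi(F)\,\psi(P/F).
$$
\end{defin}

Since $f_S\star f_T=f_{S\cup\{\rho-1\}\cup(\rho+T)}$, the convolution is again a
flag functional. The operation is associative. It is dual to the coproduct
$\Delta P=\sum F\otimes P/F$ of the Hopf algebra of polytopes in \cite{BE}.

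The flag numbers of $P$ are the coefficients of its Ehrenborg quasi-symmetric
function, which is multiplicative under joins \cite{Ehr,BE}. So everything below
can be read as a statement on quasi-symmetric functions. We need only one
consequence of multiplicativity: $\fl(P\jn Q)$ is a bilinear function of
$\fl(P)$ and $\fl(Q)$ with integer coefficients.

\subsection{The toric $g$-polynomial}

Following Stanley \cite{St2}, define $g(P,t)=\sum_i g_i(P)t^i$ by
$g(\varnothing,t)=1$ and, for $\rho=\rho(P)\geqslant1$, by the conditions
\begin{equation}\label{Toric}
\deg g(P,t)\leqslant\frac{\rho-1}{2},\qquad
t^{\rho}g(P,1/t)=\sum_{\varnothing\subseteq F\subseteq P}g(F,t)(t-1)^{\rho-\rho(F)}.
\end{equation}
The following facts are well known \cite{St2,Kal}.

\begin{prop}\label{Basic}
\begin{enumerate}
\item In each rank, $g_i$ is a flag functional.
\item If $\rho(P)\geqslant3$, then $g_1(P)=f_0(P)-\rho(P)$. Hence
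$g_1(P)\geqslant0$, with equality only for the simplex.
\item $g(P\jn Q,t)=g(P,t)\,g(Q,t)$. In particular, $g_i$ vanishes on simplices
for $i\geqslant1$.
\end{enumerate}
\end{prop}
\begin{proof}
For $i<\rho/2$ compare the coefficients of $t^{\rho-i}$ in (\ref{Toric}). The
term $F=P$ does not contribute, so $g_i$ is an integer combination of $\one$ and
of convolutions $g_j\star\one$ with $g_j$ of smaller rank. This proves 1 by
induction. For $i=1$ only $\varnothing$ and the vertices contribute, which gives
2. Finally, the products $g(F,t)g(G,t)$ satisfy (\ref{Toric}) on the faces
$F\jn G$ of $P\jn Q$, and these conditions determine $g$.
\end{proof}

We use the following consequence of the Hard Lefschetz theorem. It was proved by
Stanley \cite{St2} for rational polytopes and by Karu in general.

\begin{thm*}[\cite{Karu}]
For every convex polytope $P$ and every $i$ we have $g_i(P)\geqslant0$.
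\end{thm*}

\subsection{Marked polytopes}

For a simplicial $n$-polytope, $(g_0,\dots,g_{[n/2]})$ is the usual $g$-vector,
and all flag numbers are integer linear combinations of its entries. Let
$a^{\langle i\rangle}$ denote the $i$-th Macaulay pseudopower of $a$. An integer
sequence $(g_0,\dots,g_k)$ is an \emph{$M$-sequence} if
$$
g_0=1,\qquad g_1\geqslant0,\qquad
0\leqslant g_{i+1}\leqslant g_i^{\langle i\rangle}\quad(1\leqslant i<k).
$$
We have $0^{\langle i\rangle}=0$ and $a^{\langle i\rangle}\geqslant a$, and
$a^{\langle i\rangle}/a\to\infty$ as $a\to\infty$.

\begin{thm*}[$g$-theorem, \cite{BL,St1}]
The $g$-vectors of simplicial $n$-polytopes are exactly the $M$-sequences
$(g_0,\dots,g_{[n/2]})$.
\end{thm*}

\begin{defin}
Let $k\geqslant1$. A simplicial $2k$-polytope $X$ is \emph{marked} if
$g_k(X)=1$. Put $\gamma(X)=(g_1(X),\dots,g_k(X))$. Let $\mathcal M_k\subset\Z^k$
be the set of the vectors $\gamma(X)$ of all marked $2k$-polytopes.
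\end{defin}

The $g$-theorem gives the two properties of $\mathcal M_k$ that we need.
\begin{itemize}
\item[(M1)] Every $\gamma\in\mathcal M_k$ has positive entries, and $\gamma_k=1$.
\item[(M2)] Every integer vector with
$\gamma_1\geqslant\dots\geqslant\gamma_k=1$ belongs to $\mathcal M_k$.
\end{itemize}

On $n$-polytopes consider the flag functional
$$
s(P)=f_{\{0,\,n-1\}}(P)-n\,f_{n-1}(P)=\sum_{\dim F=n-1}\bigl(f_0(F)-n\bigr),
\qquad n\geqslant2.
$$
It is nonnegative, and it vanishes exactly on simplicial polytopes.

\section{Linear sections of the set of flag $f$-vectors}

A \emph{type} is a sequence of integers $\bk=(k_1,\dots,k_r)$ with
$r\geqslant2$ and $1\leqslant k_1<\dots<k_r$. Put
$$
\rho_l=2k_l+1,\qquad d(\bk)=\rho_1+\dots+\rho_r-1.
$$
A \emph{$\bk$-chain} in a $d(\bk)$-polytope $P$ is a chain of faces
$\varnothing=F_0\subset F_1\subset\dots\subset F_r=P$ with
$\rho(F_l/F_{l-1})=\rho_l$ for all $l$. If $\varphi_l$ is a flag functional of
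rank $\rho_l$ for each $l$, then
$$
(\varphi_1\star\dots\star\varphi_r)(P)=
\sum_{\bk\text{-chains}}\ \prod_{l=1}^r\varphi_l(F_l/F_{l-1}).
$$

\subsection{Chains of faces in a join}

Let $X_l$ be a marked $2k_l$-polytope for $l=1,\dots,r$, and let
$J=X_1\jn\dots\jn X_r$. The $\bk$-chain $F_l=X_1\jn\dots\jn X_l$ in $J$ is
called \emph{standard}. For this chain $F_l/F_{l-1}=X_l$ and
$J/F_{l-1}=X_l\jn\dots\jn X_r$. The next lemma recognizes the standard chain in
two ways, from below and from above.

\begin{lemma}\label{Join}
\begin{enumerate}
\item $X_1$ is the only face of $J$ of rank $\rho_1$ that is not a simplex.
\item If a $\bk$-chain in $J$ satisfies $g_{k_l}(F_l/F_{l-1})\ne0$ for
$l=2,\dots,r$, then it is standard.
\end{enumerate}
\end{lemma}
\begin{proof}
1. The polytope $X_1$ is not a simplex, since $g_{k_1}(X_1)=1$. Let
$G=G_1\jn\dots\jn G_r$ be any other face of rank $\rho_1$. Then $G_1\ne X_1$.
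For $l\geqslant2$ we have $G_l\ne X_l$, because $\rho_l>\rho_1$. Since the
polytopes $X_l$ are simplicial, every $G_l$ is a simplex or is empty. Hence $G$
is a simplex.

2. By (\ref{Interval}), $J/F_{r-1}=Y_1\jn\dots\jn Y_r$, where $Y_l$ is a face
polytope $X_l/G_l$. Suppose that exactly $m$ of the $Y_l$ are nonempty. By
Proposition~\ref{Basic} and the degree bound in (\ref{Toric}),
$$
k_r\leqslant\deg g(J/F_{r-1},t)\leqslant\frac{\rho_r-m}{2}=k_r-\frac{m-1}{2}.
$$
So $m=1$, and the nonempty $Y_l$ has rank $\rho_r$. As $\rho_l<\rho_r$ for
$l<r$, this forces $l=r$ and $Y_r=X_r$. Therefore
$F_{r-1}=X_1\jn\dots\jn X_{r-1}$. The same argument applied in $F_{r-1}$
determines $F_{r-2}$, and so on down to $F_1$.
\end{proof}

\subsection{The equations}

Let $\mu_l$ be the functional $g_{k_l}$ of rank $\rho_l$, and let
$\mu_{[i,j]}=\mu_i\star\dots\star\mu_j$. A factor $\mu_{[i,j]}$ with $i>j$ is
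omitted. For a flag functional $\varphi$ of rank $\rho_l$ put
$$
\varphi^{(l)}=\mu_{[1,l-1]}\star\varphi\star\mu_{[l+1,r]}.
$$
Define flag functionals of rank $d(\bk)+1$ by $A_r=\mu_{[1,r]}$ and, for
$1\leqslant l<r$, by
$$
A_l=\mu_{[1,l]}\star\one,\qquad B_l=\one^{(l)},\qquad
C_l=\mu_{[1,l-1]}\star g_1\star\one-g_1^{(l)}.
$$
Here $g_1$ has rank $\rho_l$, and the last factor $\one$ in $A_l$ and in $C_l$
has rank $\rho_{l+1}+\dots+\rho_r$. By Karu's theorem, $A_l$ and $B_l$ take
values in $\N$ on all $d(\bk)$-polytopes.

Finally, for $a=(a_1,\dots,a_r)$ with $1\leqslant a_l\leqslant k_l$ put
$$
p_a=g_{a_1}\star\dots\star g_{a_r},
$$
where the $l$-th factor has rank $\rho_l$. We regard $p(P)=(p_a(P))_a$ as an
element of $\Z^{k_1}\otimes\dots\otimes\Z^{k_r}$.

\begin{lemma}\label{Isolate}
Let $P$ be a $d(\bk)$-polytope with
\begin{equation}\label{AB}
A_1(P)=\dots=A_r(P)=B_1(P)=\dots=B_{r-1}(P)=1.
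\end{equation}
Then $P$ has a unique $\bk$-chain such that all the polytopes $X_l=F_l/F_{l-1}$
satisfy $g_{k_l}(X_l)=1$. This chain has the following properties.
\begin{enumerate}
\item $\varphi^{(l)}(P)=\varphi(X_l)$ for every $l$ and every flag functional
$\varphi$ of rank $\rho_l$.
\item $C_l(P)\geqslant0$ for $l<r$. Equality holds if and only if $X_l$ is the
only face of $P/F_{l-1}$ of rank $\rho_l$ that is not a simplex.
\item If $C_l(P)=0$ for all $l<r$, then $p_a(P)=\prod_{l=1}^r g_{a_l}(X_l)$ for
all $a$.
\end{enumerate}
\end{lemma}
\begin{proof}
The number $A_r(P)=1$ is a sum of nonnegative integers indexed by the
$\bk$-chains. So exactly one chain contributes, and each of its factors
$g_{k_l}(X_l)$ equals $1$. Fix this chain.

For $2\leqslant l\leqslant r$ the number $A_{l-1}(P)=1$ is a sum of nonnegative
integers indexed by the chains $G_1\subset\dots\subset G_{l-1}$ of faces with
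$\rho(G_i)=\rho(F_i)$. The chain $F_1\subset\dots\subset F_{l-1}$ contributes
$1$, so all the others contribute $0$. Hence
\begin{equation}\label{Lower}
(\mu_{[1,l-1]}\star\psi)(P)=\psi(P/F_{l-1})
\end{equation}
for every flag functional $\psi$ of rank $\rho_l+\dots+\rho_r$. This identity is
trivially true for $l=1$. For $l=r$ it is statement 1.

Let $l<r$ and $Q=P/F_{l-1}$. In the sums below $G$ runs over the faces of $Q$ of
rank $\rho_l$; one of them is $X_l$. By (\ref{Lower}),
$$
1=B_l(P)=\sum_G\mu_{[l+1,r]}(Q/G).
$$
The summands are nonnegative integers, and the summand with $G=X_l$ is positive
because of the fixed chain. So it equals $1$, and all the others vanish. Using
(\ref{Lower}) again, we obtain
$$
\varphi^{(l)}(P)=\sum_G\varphi(G)\,\mu_{[l+1,r]}(Q/G)=\varphi(X_l),
\qquad
C_l(P)=\sum_{G\ne X_l}g_1(G).
$$
The first identity is statement 1. The second gives statement 2, by
Proposition~\ref{Basic}.

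Suppose that $C_l(P)=0$. Since $a_l\geqslant1$, the functional $g_{a_l}$
vanishes on every $G\ne X_l$. Therefore
$$
(g_{a_l}\star\psi)(P/F_{l-1})=g_{a_l}(X_l)\,\psi(P/F_l)
$$
for every $\psi$ of rank $\rho_{l+1}+\dots+\rho_r$. Applying this for
$l=1,\dots,r-1$ gives statement 3.
\end{proof}

\begin{lemma}\label{Model}
A join $J=X_1\jn\dots\jn X_r$ of marked polytopes of dimensions
$2k_1,\dots,2k_r$ satisfies (\ref{AB}), and $C_l(J)=0$ for all $l<r$. The chain
of Lemma~\ref{Isolate} is the standard chain.
\end{lemma}
\begin{proof}
For $l<r$ apply statement 1 of Lemma~\ref{Join} to $X_l\jn\dots\jn X_r$. It
shows that $X_l$ is the only face of rank $\rho_l$ of this polytope that is not
a simplex. Since $\mu_l$ vanishes on simplices, induction on $l$ shows that only
the initial segment of the standard chain contributes to $A_l(J)$, for
$l=1,\dots,r$. Hence $A_l(J)=1$, and (\ref{Lower}) holds for the standard chain.
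Then
$$
B_l(J)=(\one\star\mu_{[l+1,r]})(X_l\jn\dots\jn X_r)=1
$$
by statement 2 of Lemma~\ref{Join}. Finally, $C_l(J)=0$ by statement 2 of
Lemma~\ref{Isolate}.
\end{proof}

\subsection{Main theorem}

All these conditions can be combined into two equations. Denote the functionals
$A_1,\dots,A_r,B_1,\dots,B_{r-1}$ by $U_1,\dots,U_{2r-1}$. Choose distinct
primes $\pi_1,\dots,\pi_{2r-1}$, and put
$$
\Phi_1=\sum_{i=1}^{2r-1}\Bigl(\prod_{j\ne i}\pi_j\Bigr)(U_i-\one),\qquad
\Phi_2=\sum_{l=1}^{r-1}C_l+\sum_{l=1}^{r}s^{(l)}.
$$

\begin{defin}
Let $\mathcal K_{\bk}$ be the class of $d(\bk)$-polytopes $P$ with
$\Phi_1(P)=\Phi_2(P)=0$. For such $P$ and $1\leqslant l\leqslant r$ put
$$
\gamma^l(P)=\bigl(g_1^{(l)}(P),\dots,g_{k_l}^{(l)}(P)\bigr)\in\Z^{k_l}.
$$
\end{defin}

\begin{thm}\label{Main}
Let $\bk$ be a type.
\begin{enumerate}
\item The map $P\mapsto(\gamma^1(P),\dots,\gamma^r(P))$ sends $\mathcal K_{\bk}$
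onto $\mathcal M_{k_1}\times\dots\times\mathcal M_{k_r}$, and
$$
p(P)=\gamma^1(P)\otimes\dots\otimes\gamma^r(P)\qquad
\text{for all }P\in\mathcal K_{\bk}.
$$
\item The flag $f$-vectors of the joins of marked polytopes of dimensions
$2k_1,\dots,2k_r$ form a linear section $\mathcal S_{\bk}$ of
$\mathcal F^{d(\bk)}$. The map in statement 1 induces a bijection
$\mathcal S_{\bk}\to\mathcal M_{k_1}\times\dots\times\mathcal M_{k_r}$.
\end{enumerate}
\end{thm}
\begin{proof}
1. Let $P\in\mathcal K_{\bk}$. Reducing the equation $\Phi_1(P)=0$ modulo
$\pi_i$, we see that $\pi_i$ divides $U_i(P)-1$. Since $U_i(P)-1\geqslant-1$, it
follows that $U_i(P)-1\geqslant0$ for every $i$. Now $\Phi_1(P)=0$ implies
(\ref{AB}), and Lemma~\ref{Isolate} applies.

By that lemma $C_l(P)\geqslant0$ and $s^{(l)}(P)=s(X_l)\geqslant0$. As
$\Phi_2(P)=0$, all these numbers vanish. So each $X_l$ is marked,
$\gamma^l(P)=\gamma(X_l)\in\mathcal M_{k_l}$, and $p(P)$ is the tensor product
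of these vectors.

Conversely, let $X_1,\dots,X_r$ be arbitrary marked polytopes of dimensions
$2k_1,\dots,2k_r$, and let $J$ be their join. By Lemmas~\ref{Model}
and~\ref{Isolate} we have $J\in\mathcal K_{\bk}$ and $\gamma^l(J)=\gamma(X_l)$.
So the map is onto.

2. The flag $f$-vector of a marked $2k$-polytope is a linear function of
$g_0,\dots,g_k$. Since $g_0=g_k$, it is a linear function of $g_1,\dots,g_k$.
The flag $f$-vector of a join is multilinear in those of the factors. So there
is an integer linear map $\Lambda$ with
$$
\fl(X_1\jn\dots\jn X_r)=\Lambda\bigl(\gamma(X_1)\otimes\dots\otimes\gamma(X_r)\bigr)
$$
for all marked $X_l$. Consider the linear section given by
$$
\Phi_1(P)=\Phi_2(P)=0,\qquad \fl(P)=\Lambda\,p(P).
$$
By statement 1 and its proof, the joins satisfy these equations. If $P$
satisfies them, then
$\fl(P)=\Lambda(\gamma^1(P)\otimes\dots\otimes\gamma^r(P))$. Thus $\fl(P)$ is
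determined by the vectors $\gamma^l(P)$, and it is the flag $f$-vector of a join
of marked polytopes.
\end{proof}

Call an integer polynomial in the entries of $\gamma^1,\dots,\gamma^r$
\emph{multiaffine} if each of its monomials contains at most one entry of each
vector $\gamma^l$, and contains it to the first power.

\begin{cor}\label{Multi}
Every multiaffine polynomial in $\gamma^1(P),\dots,\gamma^r(P)$ coincides on
$\mathcal K_{\bk}$ with a flag functional. This functional can be computed from
the polynomial.
\end{cor}
\begin{proof}
If a monomial contains no entry of $\gamma^l$, multiply it by
$\gamma^l_{k_l}=1$. Then every monomial becomes one of the functionals $p_a$.
\end{proof}

\begin{exam}
Let $\bk=(2,3)$, so that $d(\bk)=11$. In the following convolutions the first
factor is evaluated on a $4$-dimensional face, and the second on its
$6$-dimensional face polytope. Lemma~\ref{Isolate} shows that for an
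$11$-polytope the linear equations
$$
g_2\star\one=g_2\star g_3=\one\star g_3=1,\qquad g_1\star\one=g_1\star g_3
$$
imply the quadratic equation
$$
g_1\star g_1=(g_1\star g_3)\cdot(g_2\star g_1).
$$
By Lemma~\ref{Model} and (M2), the two factors on the right can be any two
positive integers.
\end{exam}

\section{Universality}

\begin{thm}\label{Univ}
Let $Z\subseteq\N^{\nu}$, $\nu\geqslant 2$, be the set of common zeros of
finitely many integer polynomials whose degree in each unknown is at most
$\delta\geqslant1$. Put $r=\nu\delta$ and $d=r^2+4r-1$. Then there are a linear
section $\mathcal S$ of $\mathcal F^d$ and flag functionals
$\ell_1,\dots,\ell_\nu$ such that
$$
(\ell_1,\dots,\ell_\nu)\colon\mathcal S\to Z
$$
is a bijection. The functionals $\ell_i$ depend only on $\nu$ and $\delta$. The
equations of $\mathcal S$ can be computed from the polynomials.
\end{thm}
\begin{proof}
Take $\bk=(2,3,\dots,r+1)$. Then $d(\bk)=\sum_{l=1}^r(2l+3)-1=d$. Add to the
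equations of $\mathcal S_{\bk}$ the linear equations $\gamma^l_i=1$ for all $l$
and all $i\geqslant2$, and put $u_l=\gamma^l_1-1$. By Theorem~\ref{Main}, (M1)
and (M2), the functionals $u_1,\dots,u_r$ map the resulting section bijectively
onto $\N^r$.

Rename them $u_{ij}$, where $1\leqslant i\leqslant\nu$ and
$1\leqslant j\leqslant\delta$, and add the equations
$u_{i1}=\dots=u_{i\delta}$. Now the functionals $\ell_i=u_{i1}$ map the section
bijectively onto $\N^\nu$.

In each of the given polynomials replace every power $x_i^e$ by
$u_{i1}\cdots u_{ie}$. The result is multiaffine. By Corollary~\ref{Multi} it
agrees on the section with a flag functional, and the value of this functional
is the value of the given polynomial at $(\ell_1,\dots,\ell_\nu)$. Setting these
functionals equal to zero defines $\mathcal S$.
\end{proof}

We recall the solution of Hilbert's tenth problem by Davis, Putnam, Robinson and
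Matiyasevich, in its universal form.

\begin{thm*}[see \cite{Mat}]
There is an integer polynomial $U(n,e,x_1,\dots,x_m)$ such that the sets
$$
W_e=\{n\in\N\colon U(n,e,x)=0\text{ for some }x\in\N^m\},\qquad e\in\N,
$$
are exactly the recursively enumerable subsets of $\N$.
\end{thm*}

\begin{cor}\label{RE}
There are a dimension $d$ and a flag functional $\ell$ of rank $d+1$ with the
following property. Every recursively enumerable subset of $\N$ has the form
$\ell(\mathcal S)$ for some linear section $\mathcal S$ of $\mathcal F^d$.
\end{cor}
\begin{proof}
Apply Theorem~\ref{Univ} to the zero set of $U$ in $\N^{m+2}$. Let $\ell$ and
$\ell'$ be the functionals corresponding to $n$ and $e$. After the equation
$\ell'=e$ is added, the set of values of $\ell$ is $W_e$.
\end{proof}

\section{Undecidability}

\subsection{Systems of inequalities}

To obtain an explicit dimension we store many unknowns in each marked polytope,
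and use the following result of Jones.

\begin{thm*}[\cite{J}]
No algorithm decides whether a given integer polynomial of degree at most $4$ in
$58$ unknowns has a zero in positive integers.
\end{thm*}

\begin{thm}\label{Ineq}
Fix $d\geqslant489$. No algorithm decides, given flag functionals
$\ell_1,\dots,\ell_m$ of rank $d+1$, whether there is a $d$-polytope $P$ with
$$
\ell_1(P)\leqslant0,\quad\dots,\quad\ell_m(P)\leqslant0.
$$
\end{thm}
\begin{proof}
For $K\geqslant62$ we have
$$
d(59,60,61,K)=363+2K,\qquad d(1,59,60,61,K)=366+2K.
$$
These numbers include all odd $d\geqslant487$ and all even $d\geqslant490$.
Choose one of these types $\bk$ with $d(\bk)=d$. Denote the last four of the
vectors $\gamma^l$ by $\beta^1,\dots,\beta^4$. Each has at least $59$ entries.
Put
$$
x^j_i=\beta^j_i-\beta^j_{i+1},\qquad
1\leqslant j\leqslant4,\quad 1\leqslant i\leqslant58.
$$

Let $q$ be an integer polynomial of degree at most $4$ in $x_1,\dots,x_{58}$.
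Replace each monomial $x_{i_1}\cdots x_{i_e}$ by $x^1_{i_1}\cdots x^e_{i_e}$.
The result is multiaffine, so on $\mathcal K_{\bk}$ it equals a flag functional
$\ell_q$. Consider the linear system
$$
\Phi_1=\Phi_2=0,\qquad
x^1_i=x^2_i=x^3_i=x^4_i\geqslant1\quad(1\leqslant i\leqslant58),\qquad
\ell_q=0,
$$
with each equation written as two inequalities. If a polytope satisfies it, then
$(x^1_1,\dots,x^1_{58})$ is a zero of $q$ in positive integers.

Conversely, given such a zero $x$, put
$$
\beta^j_i=1+x_i+x_{i+1}+\dots+x_{58}\quad(i\leqslant58),\qquad
\beta^j_i=1\quad(i\geqslant59).
$$
By (M2) and Theorem~\ref{Main} these vectors are realized by a polytope in
$\mathcal K_{\bk}$, and this polytope satisfies the system. So an algorithm for
our problem would contradict the theorem of Jones.
\end{proof}

Equivalently, no algorithm decides statements of the form
$$
\max\{\ell_1(P),\dots,\ell_m(P)\}>0\quad\text{for every $d$-polytope $P$}.
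$$
Familiar questions on face numbers have this form. An example is B\'ar\'any's
inequality $f_k\geqslant\min\{f_0,f_{d-1}\}$, proved by Hinman \cite{Hin}.

\begin{cor}
Fix $d\geqslant489$. No computable function of a solvable system of linear
inequalities in the flag numbers bounds the least number of vertices of a
$d$-polytope satisfying the system.
\end{cor}
\begin{proof}
The $d$-polytopes with at most $n$ vertices can be listed by an algorithm
\cite[Section 5.5]{Gb}. So such a bound would contradict Theorem~\ref{Ineq}.
\end{proof}

\subsection{A single inequality}

Simplicial polytopes are defined by one linear equation in the flag numbers.
Four equations suffice to define a class whose linear inequalities cannot be
determined.

\begin{thm}\label{Five}
For every sufficiently large $d$ there are flag functionals
$\Phi_1,\dots,\Phi_4$ of rank $d+1$ with the following property. Let
$\mathcal T$ be the class of $d$-polytopes on which they vanish. Then no
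algorithm decides, given a flag functional $\ell$, whether $\ell(P)\geqslant0$
for all $P\in\mathcal T$. Moreover, no algorithm decides whether five given
linear equations in the flag numbers are satisfied by some $d$-polytope.
\end{thm}
\begin{proof}
Introduce a new unknown for every monomial dividing a monomial of $U$. Then the
equation $U=0$, together with equations fixing $n$ and $e$, becomes a system of
equations of degree at most $2$. So there is a number $\nu$ such that the
solvability in $\N^\nu$ of systems
\begin{equation}\label{Quad}
q_1(x)=\dots=q_m(x)=0,\qquad\deg q_j\leqslant2,
\end{equation}
is undecidable.

Consider the types $\bk=(2,3,\dots,r,K)$, where $r\in\{2\nu+2,\,2\nu+3\}$ and
$K>r$. The numbers $d(\bk)$ include all sufficiently large integers. Choose such
a type with $d(\bk)=d$, and let $\Phi_1,\Phi_2$ be as in part 3.3. Denote the
first $2\nu+2$ of the functionals $\gamma^l_1-1$ by
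$$
u_1,\dots,u_\nu,\ w,\ v_1,\dots,v_\nu,\ z.
$$
By Theorem~\ref{Main}, (M1) and (M2), their values on $\mathcal K_{\bk}$ run
over exactly $\N^{2\nu+2}$. Put
$$
\Phi_3=w-(u_1+\dots+u_\nu),\qquad\Phi_4=z-(v_1+\dots+v_\nu).
$$
On $\mathcal T$ the pair $(u,v)$ still takes all values in
$\N^\nu\times\N^\nu$, and
$$
u_i^2=u_i\Bigl(w-\sum_{j\ne i}u_j\Bigr),\qquad
v_i^2=v_i\Bigl(z-\sum_{j\ne i}v_j\Bigr).
$$
The right-hand sides are multiaffine, and they involve disjoint sets of the
vectors $\gamma^l$. Hence every integer polynomial of degree at most $2$ in $u$
and at most $2$ in $v$ agrees on $\mathcal T$ with a multiaffine polynomial. By
Corollary~\ref{Multi} it agrees with a flag functional.

Given a system (\ref{Quad}), choose integer polynomials $\widetilde q_j(u,v)$ of
degree at most $1$ in $u$ and in $v$ with $\widetilde q_j(x,x)=q_j(x)$. Let
$\Psi$ be a flag functional that agrees on $\mathcal T$ with
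$$
\sum_{i=1}^{\nu}(u_i-v_i)^2+\sum_{j=1}^m\widetilde q_j(u,v)^2 .
$$
It takes values in $\N$ on $\mathcal T$, and it takes the value $0$ if and only
if (\ref{Quad}) is solvable. Thus $\Psi-\one\geqslant0$ holds on $\mathcal T$ if
and only if (\ref{Quad}) has no solution. The five equations in the last
statement are $\Phi_1=\dots=\Phi_4=\Psi=0$.
\end{proof}

\begin{rem}
All the polytopes constructed in the proofs are joins of simplicial polytopes.
So the results of Sections 4 and 5 that concern linear sections and linear
systems remain true for any class of convex polytopes containing these joins,
for example for rational polytopes.
\end{rem}

\section{The problem of describing flag $f$-vectors}

Membership of a given vector in $\mathcal F^d$ is decidable, because the vector
fixes the number of vertices \cite{Gb,N1}. So the problem of \cite{BE} asks for
more than an algorithm: it asks for an explicit criterion, with the $g$-theorem
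as a model. We now define a wide class of criteria of this kind.

\begin{defin}
A \emph{Macaulay condition} on $y\in\Z^N$ is a condition
$$
\alpha(y)\geqslant0,\qquad\beta(y)\leqslant\Theta(\alpha(y)),
$$
where $\alpha,\beta$ are affine functions with integer coefficients, and
$\Theta\colon\N\to\Z$ is any function with $\Theta(t)/t\to\infty$. A \emph{basic
set} is a subset of $\Z^N$ defined by finitely many linear inequalities with
integer coefficients and finitely many Macaulay conditions. A set is \emph{of
Macaulay type} if it is a finite union of images of basic sets under integer
affine maps.
\end{defin}

Unions and images allow case distinctions, congruences, finitely many exceptions
and auxiliary integer unknowns. The sets described by the theorem of Steinitz,
by the Kruskal--Katona theorem in a fixed dimension and by the $g$-theorem are
of Macaulay type. If a set is of Macaulay type, so is its intersection with the
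solution set of a system of linear equations and inequalities with integer
coefficients.

The following argument is close to those used for systems with constraints
$x\leqslant y^2$, see \cite{RHK}.

\begin{prop}\label{Mac}
Let $Y$ be a set of Macaulay type.
\begin{enumerate}
\item If $Y$ is infinite, then it contains an infinite arithmetic progression
with nonzero difference.
\item If the functions $\Theta$ in the description of $Y$ are computable, then
one can decide from this description whether $Y$ is empty.
\end{enumerate}
\end{prop}
\begin{proof}
It suffices to treat the image of one basic set under an affine map $\tau$. We
use induction on the number of Macaulay conditions
$(\alpha_j,\beta_j,\Theta_j)$.

The linear inequalities, including $\alpha_j\geqslant0$, define the set of
integer points of a rational polyhedron. This set is a finite union of images of
sets $\N^e$, $e\geqslant0$, under integer affine maps, and such a decomposition
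can be computed \cite{GS}. We treat the pieces separately. Thus we may assume
that the basic set consists of the points of $\N^e$ satisfying the inequalities
$\beta_j\leqslant\Theta_j(\alpha_j)$, and that each $\alpha_j$ is nonnegative on
all of $\N^e$. Then the coefficients of each $\alpha_j$ are nonnegative.

If some $\alpha_j$ is a constant $c$, then the $j$-th condition is the linear
inequality $\beta_j\leqslant\Theta_j(c)$, and the inductive hypothesis applies.

Otherwise take any $y\in\N^e$ with positive coordinates. As $T\to\infty$, each
$\alpha_j(Ty)$ grows linearly with positive slope, while each $\beta_j(Ty)$
grows at most linearly. Hence $Ty$ belongs to the basic set for all large
integers $T$. In particular, the set is nonempty, which proves 2. If its image
is infinite, then the linear part of $\tau$ is nonzero, and we can choose $y$
outside its kernel. Then the points $\tau(Ty)$ form the required progression.
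\end{proof}

\begin{cor}\label{Simple}
For every $d$ there is an algorithm that decides whether some simple
$d$-polytope satisfies a given system of linear equations and inequalities in
the flag numbers. The same holds for simplicial polytopes.
\end{cor}
\begin{proof}
By the $g$-theorem and duality, the flag $f$-vectors of these polytopes form
sets of Macaulay type with the computable functions
$\Theta(t)=t^{\langle i\rangle}$.
\end{proof}

For general polytopes, Theorem~\ref{Ineq} excludes every form of description
from which the solvability of linear systems could be decided, once
$d\geqslant489$. Criteria of Macaulay type fail in much smaller dimensions, even
if the functions $\Theta$ are not required to be computable.

\begin{thm}\label{NoG}
For $d=11$ and for every $d\geqslant13$ the set $\mathcal F^d$ is not of
Macaulay type.
\end{thm}
\begin{proof}
For $K\geqslant3$ we have $d(2,K)=2K+5$ and $d(1,2,K)=2K+8$. So we can choose
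one of these types $\bk$ with $d(\bk)=d$. Let $\mathcal S$ be the linear section
of $\mathcal S_{\bk}$ on which the last two vectors $\gamma^{r-1}$ and
$\gamma^r$ have the form
$$
(x,1)\quad\text{and}\quad(x,1,\dots,1)
$$
with the same $x$. Since $\mathcal M_1$ is a single point, Theorem~\ref{Main},
(M1) and (M2) show that $x$ maps $\mathcal S$ bijectively onto the positive
integers. By Corollary~\ref{Multi}, both $x$ and
$x^2=\gamma^{r-1}_1\gamma^r_1$ are flag functionals on $\mathcal S$. Hence a
linear map sends $\mathcal S$ injectively into a parabola, and no three points
of $\mathcal S$ are collinear.

If $\mathcal F^d$ were of Macaulay type, so would be the infinite set
$\mathcal S$. This contradicts Proposition~\ref{Mac}.
\end{proof}

Our equations prescribe the value $1$ to functionals whose minimum is $0$. So
they need not define a face of the convex hull of $\mathcal F^d$, and the method
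does not decide the next question. It is a version for flag numbers of
\cite[Problem 1.6]{N1}.

\begin{quest}
Is the validity of a single linear inequality for the flag numbers of all
$d$-polytopes undecidable for some fixed $d$?
\end{quest}

\begin{quest}
Do Theorems~\ref{Univ} and~\ref{Ineq} hold for ordinary $f$-vectors?
\end{quest}

\begin{quest}
What is the least $d$ for which $\mathcal F^d$ is not of Macaulay type? By the
theorem of Steinitz and Theorem~\ref{NoG}, it lies between $4$ and $11$.
\end{quest}

\end{document}
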